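\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\rank}{rank}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\DTIME}{\mathsf{DTIME}}
\newcommand{\TSAT}{\mathsf{3SAT}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bk}{{\boldsymbol{\kappa}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title{Almost-polynomial hypergraph coloring hardness\\ via linear equations with small solutions}
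\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the following tasks on $N$-vertex hypergraphs are quasi-NP-hard, for every constant $\epsilon>0$:
\begin{itemize}
\item Coloring a 2-colorable 6-uniform (or 8-uniform) hypergraph, or a 4-colorable 4-uniform hypergraph, with $2^{\Omega(\sqrt{\log N})}$ colors.
\item Coloring a 5-colorable 3-uniform hypergraph with $2^{(\log N)^{1-\epsilon}}$ colors.
\item Coloring a 3-colorable 8-uniform hypergraph, or a 2-colorable 60-uniform hypergraph, with $2^{(\log N)^{1-\epsilon}}$ colors.
\end{itemize}
The best earlier bound, over all constant uniformities and all constant promised numbers of colors, was Huang's $2^{(\log N)^{1/10-o(1)}}$ for 2-colorable 8-uniform hypergraphs. For 3-uniform hypergraphs, no super-polylogarithmic bound was known.

The first item comes from an outer verifier for the quadratic code whose matrix labels have dimension linear in the rank threshold. The others use the Hadamard code over $\Z_q$, with noise that moves the encoded value by only a small fraction of $q$. Coloring by arcs of $\Z_q$ then retains perfect completeness. To reach uniformity three, we replace multilayered label cover by overlapping tables and count arithmetic progressions inside a single table.
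\end{abstract}

\section{Introduction}

Suppose that a hypergraph on $N$ vertices can be colored with a constant number of colors so that no edge is monochromatic. The known efficient algorithms color it with $N^{\Omega(1)}$ colors, even if it is 2-colorable and 3-uniform~\cite{KNS01}. Hardness results have stayed far below this. Guruswami, Harsha, H{\aa}stad, Srinivasan and Varma~\cite{GHHSV}, building on Dinur and Guruswami~\cite{DG13}, were the first to pass polylogarithmically many colors. They proved quasi-NP-hardness of coloring 2-colorable 8-uniform hypergraphs with $2^{2^{\Omega(\sqrt{\log\log N})}}$ colors. Khot and Saket~\cite{KS14} reached $2^{(\log N)^{\Omega(1)}}$ colors at uniformity 12, and Varma~\cite{Var15} lowered the uniformity to 8. Huang~\cite{Hua15} then obtained $2^{(\log N)^{1/10-o(1)}}$ colors, which to our knowledge is the best bound so far.

The last three results use the \emph{quadratic code}, which lists the values of all quadratic forms at a point of $\F_2^m$. Their outer verifiers have to defeat every labeling by low-rank matrices, and this is one source of loss. The code itself is another. Its tables have $2^{\Theta(m^2)}$ entries, while its noise, a product of two linear forms, damps Fourier coefficients by a factor no smaller than $2^{-O(m)}$. The usual analysis therefore stops at $2^{O(\sqrt{\log N})}$ colors. Much stronger bounds are known if perfect completeness is given up: Khot and Saket~\cite{KS14a} proved a factor of $2^{(\log N)^{1-\epsilon}}$ for independent sets in 4-uniform hypergraphs that are only \emph{almost} 2-colorable.

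\subsection{Hypergraph coloring results}

We first remove the loss in the outer verifier and reach the limit just described.

\begin{theorem}[2-colorable 6-uniform hypergraphs]\label{thm:2c6u}
Fix $h\ge 6$. Unless $\NP\subseteq\DTIME(2^{O(\log^4 n)})$, no polynomial time algorithm can tell apart the following cases for an $h$-uniform hypergraph $H$ on $N$ vertices:
\begin{itemize}
\item $H$ is $2$-colorable;
\item $H$ has no independent set of size $N/2^{\Omega(\sqrt{\log N})}$.
\end{itemize}
\end{theorem}

For $h=8$, this strengthens the main theorem of~\cite{GHHSV} and raises Huang's exponent from $1/10-o(1)$ to $1/2$.\footnote{An early version of~\cite{Hua15} announced the exponent $1/4-o(1)$. A remark in the arXiv source of~\cite{Hua15} attributes a 6-uniform version of Huang's bound to Khot, Saket and Thiruvenkatachari. We have not seen that work, and our claim of novelty concerns the number of colors.} As in~\cite{KS14,Var15,Hua15}, the reduction takes quasi-polynomial time; the one in~\cite{GHHSV} is faster. The query doubling method of~\cite{GHHSV} carries the bound over to four colors and four queries, where Varma~\cite{Var15} had proved hardness for $2^{(\log N)^{\Omega(1)}}$ colors.

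\begin{theorem}[4-colorable 4-uniform hypergraphs]\label{thm:4c4u}
Unless $\NP\subseteq\DTIME(2^{O(\log^4 n)})$, no polynomial time algorithm can tell apart the following cases for a $4$-uniform hypergraph $H$ on $N$ vertices:
\begin{itemize}
\item $H$ is $4$-colorable;
\item $H$ has no independent set of size $N/2^{\Omega(\sqrt{\log N})}$.
\end{itemize}
\end{theorem}

Our main result uses a different inner verifier. It attains, with perfect completeness, the factor known in the almost colorable case.

\begin{theorem}[almost-polynomial hardness]\label{thm:main}
Fix $\epsilon>0$ and $(c,h)\in\{(5,3),(4,6),(3,8),(2,60)\}$. Unless $\NP\subseteq\DTIME(2^{(\log n)^{O(1)}})$, no polynomial time algorithm can tell apart the following cases for an $h$-uniform hypergraph $H$ on $N$ vertices:
\begin{itemize}
\item $H$ is $c$-colorable;
\item $H$ has no independent set of size $N/2^{(\log N)^{1-\epsilon}}$.
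\end{itemize}
The same holds for every larger constant uniformity.
\end{theorem}

The exponent cannot exceed $1$, since $N$ colors always suffice. We have not optimized the number 60. For 3-uniform hypergraphs, the earlier bounds were $(\log N)^{\Omega(1/\log\log\log N)}$ colors in the 3-colorable case~\cite{GHHSV} and, recently, $(\log N)^{\Omega(1)}$ colors in the 2-colorable case~\cite{BPR26}. Theorem~\ref{thm:main} gives far more colors under a weaker promise; it does not improve the bounds for those two promises. Hardness for every \emph{constant} number of colors is now known even for 3-colorable graphs~\cite{FMW26,OAI26}.

\subsection{Perfect completeness via small noise}

Consider the Hadamard code of an assignment $y$ over $\Z_q$, which lists $f(y)$ for all linear forms $f$. Divide $\Z_q$ into five arcs and color $f$ by the arc containing $f(y)$. If $f_1+f_2-2f_3$ evaluates to roughly $q/2$, the three forms cannot all have the same color. We may thus add noise without any loss in completeness, as long as its value at $y$ is always much smaller than $q$. A sum of $q/1000$ forms with values in $\{0,\pm1\}$ is such a noise.

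For this to be useful, we need linear systems in which certain forms take values in $\{0,\pm1\}$ in the completeness case, while a constant fraction of them are at distance $\Omega(q)$ from zero for every near-solution in the soundness case. We construct such systems with constant arity and with variables whose names have only $q^{\epsilon}\log n$ bits. They encode superpositions of labels as multilinear forms. With vectors in place of residues, the same construction gives the outer verifier for Theorems~\ref{thm:2c6u} and~\ref{thm:4c4u}.

Three queries present a further difficulty. The reductions for 3-uniform hypergraphs cited above use multilayered label cover, with at least as many layers as colors, and this confines them to polylogarithmic bounds. Our test makes all its queries in one table. Consistency is enforced by letting tables overlap, in subgroups of small index in each coordinate.

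Several ingredients are borrowed. The Fourier decoding follows H{\aa}stad~\cite{Has01}. Superpositions of labels appear in the lattice reductions of Arora, Babai, Stern and Sweedyk~\cite{ABSS97}, and low-rank soundness is due to Khot and Saket~\cite{KS14} (see also~\cite{GRT26}). Our six-query test modifies the eight-query test of~\cite{GHHSV,Var15}. Linking tables through shared subgroups is in the spirit of Khot, Minzer and Safra~\cite{KMS17}, and Section~\ref{sec:grid} uses the query pattern of Samorodnitsky and Trevisan~\cite{ST00}. Coloring by arcs of a circle, with a half-shift along edges, is also used in~\cite{OAI26}, there with long codes and constant soundness.

\subsection*{Organization}
Section~\ref{sec:prelims} collects the tools we need, and Section~\ref{sec:systems} constructs the two systems of equations. Theorems~\ref{thm:2c6u} and~\ref{thm:4c4u} are proved in Sections~\ref{sec:2c6u} and~\ref{sec:4c4u}. Sections~\ref{sec:5c3u} and~\ref{sec:grid} prove Theorem~\ref{thm:main} and do not depend on those two sections.

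\section{Preliminaries}\label{sec:prelims}

Throughout, $\phi$ is a $\TSAT$ instance of sufficiently large size $n$, and $\log$ has base 2.

\subsection{Label cover and repetition}

\begin{theorem}[PCP theorem and parallel repetition \cite{AS98,ALMSS98,Raz98}]\label{thm:lc}
There is a constant $\epsilon_0>0$ with the following property. From $\phi$ and $m\geq 1$, one can construct in time $n^{O(m)}$ a bipartite multigraph $(U,V,E)$ and, for each edge, a map $\pi:[7]^m\to\{0,1\}^m$ that is a product of $m$ maps $[7]\to\{0,1\}$. Say that a labeling satisfies an edge $(u,v)$ if its map sends the label of $u$ to the label of $v$. If $\phi$ is satisfiable, some labeling satisfies every edge. Otherwise, every labeling satisfies at most a $2^{-\epsilon_0m}$ fraction of the edges.
\end{theorem}

A two-prover game is a \emph{projection game} if, given the questions and the first prover's answer, at most one answer of the second prover is accepted.

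\begin{theorem}[\cite{Rao11,DS14}]\label{thm:rep}
There is a constant $c_1\in(0,1]$ such that the $m$-fold parallel repetition of any projection game of value at most $1-\gamma$ has value at most $\exp(-c_1\gamma^2m)$.
\end{theorem}

\begin{lemma}\label{lem:rep}
Let $\cG$ be a projection game of value at most $1-\gamma$. Let $T\subseteq[r]$ contain each element independently with probability $p$. Two provers, who share $T$ and further randomness, play an independent copy of $\cG$ for each $i\in T$. For every integer $1\le b\le r$, the probability that they lose at most $b$ copies is at most
\[(e^2r/b)^b\exp(-c_1\gamma^2pr/2).\]
\end{lemma}
\begin{proof}
Put $a=c_1\gamma^2\le1$, and fix $T$ and the provers' randomness. There are at most $(er/b)^b$ sets of at most $b$ copies. For each such set, the other copies are all won with probability at most $e^{-a(|T|-b)}\le e^be^{-a|T|}$. Finally, $\E e^{-a|T|}=(1-p(1-e^{-a}))^r\le e^{-apr/2}$.
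\end{proof}

\subsection{Functions on abelian groups}

For $x\in\R/\Z$, let $\|x\|$ be its distance from $0$. For $z\in\Z_q$, we abbreviate $\|z/q\|$ to $\|z\|$. Since $|\sin\pi x|\ge2\|x\|$,
\begin{equation}\label{eq:cos}
|\cos(\pi z/q)|\le\exp(-2\|z\|^2).
\end{equation}
If $G$ is a finite abelian group with $qG=0$, its characters are $\chi_\alpha(f)=\exp(2\pi i\,\alpha(f)/q)$, where $\alpha$ ranges over the homomorphisms $G\to\Z_q$. We write $\widehat A(\alpha)=\E_f[A(f)\overline{\chi_\alpha(f)}]$. By Parseval's identity, $\sum_\alpha|\widehat A(\alpha)|^2\le1$ whenever $|A|\le1$.

A map is \emph{multi-additive} if it is additive in each argument. Two maps are \emph{$\theta$-close} if they differ on at most a $\theta$ fraction of inputs. The next two lemmas follow from known results by standard arguments, given in Appendices~\ref{app:mult} and~\ref{app:ap}.

\begin{lemma}\label{lem:mult}
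Let $G,\Gamma$ be finite abelian groups and $F:G^t\to\Gamma$.
\begin{enumerate}
\item If $F$ is multi-additive and nonzero, it is nonzero on at least a $2^{-t}$ fraction of inputs.
\item Suppose that, for each $j\in[t]$, the identity $F(\dots,f_j+f_j',\dots)=F(\dots,f_j,\dots)+F(\dots,f_j',\dots)$ fails with probability at most $\beta$ on uniform inputs. Then $F$ is $50^t\beta$-close to a multi-additive map.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:ap}
There is an absolute constant $c_2$ with the following property. Let $q$ be a product of $s$ distinct odd primes, each at most $\ell$, and let $G$ be a finite abelian group with $qG=0$. If $B\subseteq G$ has density $\beta$, then
\[\Pr_{f,g\in G}[f-g,\ f,\ f+g\in B]\ge(\beta/2)^{(c_2\log\ell)^s}.\]
\end{lemma}

\subsection{From tests to hypergraphs}

A \emph{test} on a set $\Omega$ queries a random tuple of $h_0$ points of $\Omega$. It accepts a coloring of $\Omega$ if these points do not all have the same color. A set $A\subseteq\Omega$ \emph{contains a query tuple} if, with positive probability, all the queried points lie in $A$. The following lemma disposes of weights and repeated queries.

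\begin{lemma}\label{lem:hyper}
Let $\mu$ be the image of the uniform distribution under a map $W\to\Omega$, let $h\ge h_0$ be a constant, and let $\delta\in(0,1)$. Given the list of query tuples, one can construct in polynomial time in $|W|/\delta$ an $h$-uniform hypergraph $H$ on $N=|W|\lceil h/\delta\rceil$ vertices such that:
\begin{enumerate}
\item if the test always accepts some $c$-coloring, then $H$ is $c$-colorable;
\item if every $A$ with $\mu(A)\ge\delta$ contains a query tuple, then $H$ has no independent set of size $2\delta N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\lceil h/\delta\rceil$ copies of each element of $W$. An $h$-set of copies is an edge if its image in $\Omega$ contains a query tuple. Colorings pull back, which gives the first item. Given a set of $2\delta N$ vertices, at least a $\delta$ fraction of the elements of $W$ have $h$ or more copies in it. Their image contains a query tuple. Choose one copy for each distinct entry of that tuple, and add further copies until there are $h$. This is an edge inside the set.
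\end{proof}

\section{Two systems of equations}\label{sec:systems}

Fix an integer $t\ge1$; implicit constants in this section may depend on $t$. Put
\[w=2^t+2,\qquad \theta=10^{-6t},\qquad \gamma=\frac{\theta}{48t\cdot50^t},\qquad c_0=\frac3{\epsilon_0}.\]
A \emph{system} consists of a set $X$ of variables, a special variable $x_0\notin X$, and a list $\cC$ of constraints. Each constraint has a \emph{scope}, which is a list of exactly $w$ distinct variables of $X$. It involves no other variables except $x_0$.

In the first system, a constraint is a linear form over $\Z_q$, marked either \emph{exact} or \emph{small}. An assignment $y$ in $\Z_q$ \emph{violates} an exact form $L$ if $L(y)\ne0$, and violates a small form $L$ if $\|L(y)\|\ge\gamma$.

\begin{theorem}[small solutions]\label{thm:small}
For $q\ge2$, such a system can be constructed from $\phi$ in time $2^{O((\log n+q^{2c_0/t})\log q)}$, with the following properties.
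\begin{itemize}
\item If $\phi$ is satisfiable, some assignment with $y(x_0)=1$ gives all exact forms the value $0$ and all small forms values in $\{0,\pm1\}$.
\item Otherwise, every assignment with $y(x_0)\ne0$ violates at least a $\gamma$ fraction of the constraints.
\end{itemize}
\end{theorem}

In the second system, a constraint requires a linear or homogeneous quadratic form over $\F_2$ to vanish. We also evaluate these forms on assignments of vectors in $\F_2^d$. Linear forms then have vector values, and a monomial $xx'$ has the value $\langle y(x),y(x')\rangle$, the standard dot product.

\begin{theorem}[vector solutions]\label{thm:vector}
For $d\ge2$, such a system can be constructed from $\phi$ in time $2^{O(\log n\log d+d^{c_0/t})}$, with the following properties.
\begin{itemize}
\item If $\phi$ is satisfiable, some assignment in $\F_2$ with $y(x_0)=1$ satisfies all the constraints.
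\item Otherwise, every assignment in $\F_2^d$ with $\langle y(x_0),y(x_0)\rangle=1$ violates at least a $\gamma$ fraction of the constraints.
\end{itemize}
\end{theorem}

\subsection{The common linear equations}

Let $q,K\ge2$. Apply Theorem~\ref{thm:lc} with $m=t\rho$, where $\rho=\lceil\log(4K)/(\epsilon_0t)\rceil$. The soundness is at most $1/(4K)$. Grouping the coordinates, write the label sets as $\Sigma^t$ and $\Delta^t$, where $\Sigma=[7]^\rho$ and $\Delta=\{0,1\}^\rho$. Each edge map is then a product $\pi_1\times\dots\times\pi_t$, and $|\Sigma|\le7(4K)^{c_0/t}$.

The set $X$ has a variable $x_{u,f}$ for each $u\in U$ and $f=(f_1,\dots,f_t)\in(\Z_q^\Sigma)^t$, and a variable $x_{v,g}$ for each $v\in V$ and $g\in(\Z_q^\Delta)^t$. If $u$ has label $a$, the \emph{intended} value of $x_{u,f}$ is $\prod_jf_j(a_j)$. The intended value of $x_{v,g}$ is defined in the same way, and that of $x_0$ is $1$.

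For a finite $\Z_q$-module $\Gamma$, the multi-additive maps $(\Z_q^\Sigma)^t\to\Gamma$ are exactly the maps
\[P_z(f)=\sum_{a\in\Sigma^t}z(a)\prod_jf_j(a_j),\qquad z:\Sigma^t\to\Gamma.\]
We read such a map by self-correction. For $S\subseteq[t]$, let $f_S$ agree with $f$ on the slots in $S$ and be zero on the others. Define the linear form
\[D_u(f;f^*)=\sum_{S\subseteq[t]}(-1)^{t-|S|}\,x_{u,\,f^*+f_S}.\]
If $y(x_{u,\cdot})=P_z$, this form has the value $P_z(f)$. For uniform $f^*$, each $f^*+f_S$ is uniform. Hence, if $y(x_{u,\cdot})$ is $\theta$-close to $P_z$, then for every $f$,
\begin{equation}\label{eq:correct}
\Pr_{f^*}\big[D_u(f;f^*)(y)\ne P_z(f)\big]\le2^t\theta.
\end{equation}

Choose a uniform edge $(u,v)$, and choose $j\in[t]$ and $f,f',f^*,g$ uniformly and independently. This defines three families of exact constraints:
\begin{itemize}
\item[(L)] $x_{u,(\dots,f_j+f'_j,\dots)}=x_{u,(\dots,f_j,\dots)}+x_{u,(\dots,f'_j,\dots)}$, where the other slots are those of $f$;
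\item[(N)] $D_u(\mathbf1;f^*)=x_0$, where $\mathbf 1$ is the tuple of all-ones functions;
\item[(P)] $D_u(g\circ\pi;f^*)=x_{v,g}$, where $g\circ\pi=(g_1\circ\pi_1,\dots,g_t\circ\pi_t)$.
\end{itemize}
Each system adds a fourth family. We list one constraint from each of the four families for every outcome of all the random choices, and pad scopes arbitrarily to size $w$. The construction takes time $n^{O(\log K)}q^{O(|\Sigma|)}$. The intended assignment of a satisfying labeling satisfies (L), (N) and (P).

\begin{lemma}\label{lem:support}
Let $\phi$ be unsatisfiable. Let $y$ be an assignment in a finite $\Z_q$-module $\Gamma$ that violates at most a $4\gamma$ fraction of each of (L), (N) and (P). Let $\lambda:\Gamma\to\Z_q$ be a homomorphism with $\lambda(y(x_0))\ne0$. Then, for at least half of the edges $(u,v)$, the table $y(x_{u,\cdot})$ is $\theta$-close to some $P_z$ for which $\lambda\circ z$ has more than $K$ nonzero entries.
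\end{lemma}
\begin{proof}
For each $u$, fix a multi-additive map $P_{z_u}$ nearest to $y(x_{u,\cdot})$. For each $v$, define $z_v:\Delta^t\to\Gamma$ in the same way. Call an edge \emph{good} if, conditioned on it, each of the three families is violated with probability at most $48\gamma$. By Markov's inequality, at least $3/4$ of the edges are good.

Fix a good edge. By (L) and Lemma~\ref{lem:mult}, the table $y(x_{u,\cdot})$ is within distance $50^t\cdot48t\gamma=\theta$ of $P_{z_u}$. By (N) and~\eqref{eq:correct}, we have $\sum_az_u(a)=P_{z_u}(\mathbf1)=y(x_0)$. By (P) and~\eqref{eq:correct}, the multi-additive map $g\mapsto P_{z_u}(g\circ\pi)$ is within distance $(2^t+1)\theta<2^{-t-1}$ of $y(x_{v,\cdot})$. By Lemma~\ref{lem:mult} it is the unique nearest one, so it equals $P_{z_v}$. Comparing coefficients gives
\[z_v(b)=\sum_{a:\,\pi(a)=b}z_u(a)\qquad\text{for all }b\in\Delta^t.\]
In particular $\sum_b\lambda(z_v(b))\ne0$. So the support of $\lambda\circ z_v$ is nonempty, and each of its elements has a preimage in the support of $\lambda\circ z_u$.

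Label every vertex by a uniform element of the corresponding support, or arbitrarily if that support is empty. A good edge on which $\lambda\circ z_u$ has at most $K$ nonzero entries is satisfied with probability at least $1/K$. Such edges therefore make up at most $1/4$ of all edges.
\end{proof}

\subsection{Small solutions}

Let $\sigma=(\sigma_1,\dots,\sigma_t)\in(\Z_q^\Sigma)^t$ have independent entries, equal to $0,1,-1$ with probabilities $\frac12,\frac14,\frac14$. For an array $z$ with entries in $\Z_q$, let $\psi(z)=\min\{1,\sum_a\|z(a)\|^2\}$.

\begin{lemma}\label{lem:anti}
For every $z:\Sigma^t\to\Z_q$, we have $\|P_z(\sigma)\|^2\ge10^{-4t}\psi(z)$ with probability at least $10^{-4t}$.
\end{lemma}
\begin{proof}
We substitute one slot at a time. Let $z$ be indexed by $\Sigma\times B$, and put $S_b=\sum_a\sigma_1(a)z(a,b)$. It suffices to prove that $\psi(S)\ge10^{-4}\psi(z)$ with probability at least $10^{-4}$.

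Let $m_b=\psi(z(\cdot,b))$ and $m=\sum_bm_b\ge\psi(z)$. We may assume $m>0$. By~\eqref{eq:cos},
\[\E\cos(2\pi S_b/q)=\prod_a\cos^2(\pi z(a,b)/q)\le e^{-4m_b}.\]
Since $1-\cos2\pi x\le2\pi^2\|x\|^2$ and $m_b\le1$, it follows that $\E\|S_b\|^2\ge(1-e^{-4})m_b/(2\pi^2)\ge m_b/21$. Next, lift each $z(a,b)/q$ to $[-\frac12,\frac12]$. The fourth moment bound for sums of independent symmetric variables gives $\E\|S_b\|^4\le3(\sum_a\|z(a,b)\|^2)^2$. As $\|S_b\|\le1$, we get $\E\|S_b\|^4\le3m_b^2$.

Thus $Y=\sum_b\|S_b\|^2$ has $\E Y\ge m/21$ and, by Minkowski's inequality, $\E Y^2\le3m^2$. The Paley--Zygmund inequality gives $\Pr[Y\ge m/42]\ge1/(12\cdot21^2)>10^{-4}$. On this event, $\psi(S)\ge\psi(z)/42$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Take $K=q^2$. The fourth family consists of the small forms $D_u(\sigma;f^*)$. Their intended values are $\prod_j\sigma_j(a_j)\in\{0,\pm1\}$, which proves completeness.

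Suppose $\phi$ is unsatisfiable, $y(x_0)\ne0$, and $y$ violates less than a $\gamma$ fraction of the constraints. Then it violates at most a $4\gamma$ fraction of each family. Apply Lemma~\ref{lem:support} with $\lambda$ the identity. On half of the edges, the resulting $z$ has more than $q^2$ nonzero entries, so $\psi(z)=1$. Note that $10^{-2t}\ge\gamma$. By Lemma~\ref{lem:anti} and~\eqref{eq:correct}, the fraction of violated small forms is at least $\frac12(10^{-4t}-2^t\theta)>4\gamma$, a contradiction.
\end{proof}

\subsection{Vector solutions}

\begin{proof}[Proof of Theorem~\ref{thm:vector}]
Take $q=2$ and $K=d$. The fourth family is
\[x_{u,f}\,x_{u,f'}=x_0\,D_u(ff';f^*),\]
where $ff'$ is the pointwise product in each slot. The intended assignment satisfies it.

Suppose $\phi$ is unsatisfiable and $y$ is an assignment in $\F_2^d$, with $\langle y(x_0),y(x_0)\rangle=1$, that violates less than a $\gamma$ fraction of the constraints. Apply Lemma~\ref{lem:support} with $\lambda=\langle y(x_0),\cdot\rangle$. For each of the resulting edges, consider
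\[F(f,f')=\langle P_z(f),P_z(f')\rangle-\lambda(P_z(ff')),\]
which is additive in each of its $2t$ arguments. If $F$ were zero, substituting indicator functions would give $\langle z(a),z(a')\rangle=\lambda(z(a))\cdot\mathbf1[a=a']$. The vectors $z(a)$ with $\lambda(z(a))=1$ would be orthonormal, hence linearly independent. This is impossible, since there are more than $d$ of them.

So $F$ is nonzero on at least a $4^{-t}$ fraction of inputs. By~\eqref{eq:correct}, the violated fraction of the fourth family is at least $\frac12(4^{-t}-(2^t+2)\theta)>4\gamma$, a contradiction.
\end{proof}

\section{Hardness of coloring 2-colorable 6-uniform hypergraphs}\label{sec:2c6u}

Let $t=\lceil2c_0\rceil$, $k=\lceil\log n\rceil^2$, $d=14k$ and $r=c_3d$, where $c_3$ is a large integer constant. Take the system of Theorem~\ref{thm:vector}. It has $\log|\cC|=O(k)$.

Let $I=\{0\}\cup([r]\times[w])$, and let $\cQ$ be the space of formal homogeneous quadratic polynomials over $\F_2$ in indeterminates $Z_a$, $a\in I$. We identify linear functionals on $\cQ$ with symmetric matrices $M$ by setting $M(Z_aZ_b)=M_{ab}$. For linear forms $g,g'$, viewed as vectors, $M(gg')=g^{\top}Mg'$.

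Given a tuple $\bC=(C_1,\dots,C_r)$ of constraints, the index $0$ \emph{names} $x_0$, and $(i,j)$ names the $j$th variable in the scope of $C_i$. Write $C_i$ as a form in $Z_0,Z_{(i,1)},\dots,Z_{(i,w)}$. Let $J_\bC\subseteq\cQ$ be spanned by the quadratic forms $C_i$, together with the products $C_iZ_a$ for linear $C_i$ and $a\in I$.

A random \emph{view} $\bv$ of $\bC$ is obtained as follows. Choose a uniform subset $S\subseteq[r]$, and a uniform $j_i\in[w]$ for each $i\notin S$. The view records $S$, the constraints $C_i$ for $i\in S$, and the variable named by $(i,j_i)$ for $i\notin S$. It records nothing else. Put $I_S=\{0\}\cup(S\times[w])$ and $I_\bv=I_S\cup([r]\setminus S)$. Let $\pi:I_\bv\to I$ be the identity on $I_S$ and send $i\notin S$ to $(i,j_i)$. For a quadratic form $f$ in indeterminates indexed by $I_\bv$, let $f^\pi\in\cQ$ be obtained by renaming along $\pi$. Then $M(f^\pi)=M^\pi(f)$, where $M^\pi$ is the corresponding principal submatrix.

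The test acts on $\Omega=\cC^r\times\cQ$, with the uniform measure.

\medskip\noindent{\bf 2-Color 6-Uniform Test}
\begin{enumerate}
\item Choose a uniform $\bC$ and a view $\bv$ of it, with map $\pi$. Sample $(\bC',\pi')$ independently from the conditional distribution of $(\bC,\pi)$ given $\bv$.
\item Choose, uniformly and independently, a quadratic form $f$ indexed by $I_\bv$, linear forms $g,h_1,h_2$ indexed by $I$, and $\zeta_1,\zeta_2\in J_\bC$. Put
\[\eta_1=f^\pi+gh_1+\zeta_1,\qquad\eta_2=f^\pi+(g+Z_0)h_2+\zeta_2,\qquad\eta_3=f^{\pi'}+Z_0^2.\]
\item Choose independent uniform $p_1,p_2,p_3\in\cQ$, and query
\[(\bC,p_1),\ (\bC,p_1+\eta_1),\ (\bC,p_2),\ (\bC,p_2+\eta_2),\ (\bC',p_3),\ (\bC',p_3+\eta_3).\]
\end{enumerate}

\begin{lemma}[Completeness]\label{lem:6comp}
If $\phi$ is satisfiable, the test always accepts some $2$-coloring.
\end{lemma}
\begin{proof}
Let $y$ be the satisfying assignment of Theorem~\ref{thm:vector}. Color $(\bC,p)$ by the value of $p$ when each $Z_a$ is replaced by the value of the variable that $a$ names. All of $J_\bC$ evaluates to $0$, and $f^\pi$ and $f^{\pi'}$ have the same value. If that value is $0$, then $\eta_3$ evaluates to $1$. If it is $1$, then $\eta_1$ evaluates to $1$ when $g$ evaluates to $0$, and $\eta_2$ does so otherwise. In every case, one of the three pairs receives two colors.
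\end{proof}

\begin{lemma}[Soundness]\label{lem:6sound}
If $\phi$ is unsatisfiable, every $A\subseteq\Omega$ of density at least $2^{-k}$ contains a query tuple.
\end{lemma}

The proof uses the following \emph{matrix game}. The first prover receives a uniform $\bC$ and answers with a symmetric matrix $M$ indexed by $I$. The second receives a view $\bv$ of $\bC$. They win if the second answer is $M^\pi$ and $M$ is \emph{admissible}, meaning that $\rank M\le d$, $M_{00}=1$ and $M(J_\bC)=0$. We prove the next two claims at the end of the section. Both assume that $\phi$ is unsatisfiable.

\begin{claim}\label{clm:matrix}
If $c_3$ is large enough, the matrix game has value at most $2^{-d}$.
\end{claim}

\begin{claim}\label{clm:weights}
For each $\bC$, let $a_\bC(M_1,M_2)$ and $b_\bC(M_3)$ be nonnegative weights, each with total at most $1$. Then
\begin{equation}\label{eq:weights}
\E\sum_{M_1,M_2,M_3}a_\bC(M_1,M_2)\,b_{\bC'}(M_3)\prod_{i=1}^3\chi_{M_i}(\eta_i)
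\end{equation}
is at least $\E[a_\bC(0,0)\,b_{\bC'}(0)]-2\cdot2^{-d/2}$.
\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:6sound}]
Let $A_\bC:\cQ\to\{0,1\}$ be the indicator of $A$ on the table of $\bC$, and let $\delta_\bC$ be its mean. We have $\E_p[A_\bC(p)A_\bC(p+\eta)]=\sum_M\widehat A_\bC(M)^2\chi_M(\eta)$. So the probability that all six queries lie in $A$ is~\eqref{eq:weights}, with
\[a_\bC(M_1,M_2)=\widehat A_\bC(M_1)^2\widehat A_\bC(M_2)^2,\qquad b_\bC(M_3)=\widehat A_\bC(M_3)^2.\]
Given $\bv$, the tuples $\bC$ and $\bC'$ are independent and identically distributed. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\E[\delta_\bC^4\delta_{\bC'}^2]\ge\E_\bv\big[\E[\delta_\bC\mid\bv]^6\big]\ge2^{-6k}>2\cdot2^{-d/2}.
\end{equation}
Claim~\ref{clm:weights} shows that the probability is positive.
\end{proof}

For Claim~\ref{clm:matrix}, we need a classical factorization.

\begin{fact}[Albert \cite{Alb38}]\label{fact:albert}
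A symmetric matrix $R$ over $\F_2$ with a nonzero diagonal entry can be written as $FF^\top$, where $F$ has $\rank R$ columns. These columns are then linearly independent.
\end{fact}

\begin{proof}[Proof of Claim~\ref{clm:matrix}]
For $y^*\in\F_2^d$ with $\langle y^*,y^*\rangle=1$, define a projection game $\cG(y^*)$. The first prover receives a uniform constraint, and must give vectors for its scope that satisfy it when $x_0=y^*$. The second receives a uniform variable of that scope, and must give the same vector for it. The second prover's strategy is a vector assignment. By Theorem~\ref{thm:vector}, the value is therefore at most $1-\gamma/w$.

Fix deterministic strategies in the matrix game. We first show that the rows in $I_S$ span most of an admissible answer $M$. Fix $\bC$, and hence $M$, and reveal $S$ in increasing order. Call $i$ \emph{fresh} if some row in $\{i\}\times[w]$ lies outside the span of the rows in $I_{S\cap[i-1]}$. Given the past, a fresh $i$ joins $S$ with probability $1/2$, and the dimension of the span then increases. This can happen at most $d$ times. By Hoeffding's inequality, there are more than $8d$ fresh indices with probability at most
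\[\Pr[\mathrm{Bin}(8d,1/2)\le d]\le e^{-9d/4}\le2^{-d-1}.\]

Now the provers play copies of $\cG(y^*)$ indexed by $T=[r]\setminus S$, with $S$ and $(C_i)_{i\in S}$ as shared randomness. They can compute $\bC$ and $\bv$, respectively, and hence their matrices. They agree in advance on one factorization $R=FF^\top$ for each matrix $R$ covered by Fact~\ref{fact:albert}. Each prover takes $R$ to be the $I_S\times I_S$ block of its own matrix. To an index $a$, it assigns the unique vector $y_a$ for which $Fy_a$ is the restriction of column $a$ to $I_S$, padded with zeros to length $d$. If this is not possible, the answer is arbitrary.

Suppose the provers win the matrix game. Then they use the same $R$ and $F$, and they have the same restricted column for $(i,j_i)$ for each $i\in T$. Suppose that row $a$ of $M$ equals $\nu_a^\top M[I_S,I]$ for some vector $\nu_a$. Then $M[I_S,a]=R\nu_a$, so $y_a=F^\top\nu_a$. For two such indices,
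\[\langle y_a,y_b\rangle=\nu_a^\top R\nu_b=M_{ab}.\]
This applies to $0$ and to every $(i,j)$ with $i$ not fresh. In particular $\langle y_0,y_0\rangle=1$.

Let $i\in T$ not be fresh. If $C_i$ is quadratic, the vectors satisfy it because $M(C_i)=0$. If $C_i$ is linear, the equations $M(C_iZ_a)=0$ say that the corresponding sum of columns of $M$ is zero. Since $F$ is injective, the same sum of vectors is zero. So if $y_0=y^*$, the provers win copy $i$.

Take a union bound over $y^*$, and apply Lemma~\ref{lem:rep} with $b=8d$ and $p=1/2$. The value of the matrix game is at most
\[2^{-d-1}+2^d\,(e^2c_3/8)^{8d}\exp\!\big(-c_1\gamma^2c_3d/(4w^2)\big).\]
This is at most $2^{-d}$ when $c_3$ is a large enough constant.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:weights}]
Average $\prod_i\chi_{M_i}(\eta_i)$ over the choices in Step 2 of the test. The result is zero unless
\begin{equation}\label{eq:consistent}
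(M_1+M_2)^\pi=M_3^{\pi'}\qquad\text{and}\qquad M_1(J_\bC)=M_2(J_\bC)=0.
\end{equation}
When these hold, it equals
\[(-1)^{(M_3)_{00}}\Pr_g\big[M_1g=0\text{ and }M_2(g+Z_0)=0\big].\]
The term $M_1=M_2=M_3=0$ contributes $\E[a_\bC(0,0)b_{\bC'}(0)]$. It remains to bound the negative terms.

If $M_1$ or $M_2$ has rank above $d/2$, the displayed probability is at most $2^{-d/2}$. All these terms together contribute at least $-2^{-d/2}$.

In every other negative term, \eqref{eq:consistent} holds and $(M_1+M_2)_{00}=(M_3)_{00}=1$, so $M_1+M_2$ is admissible. Let the first prover sample $(M_1,M_2)$ according to $a_\bC$ and answer $M_1+M_2$. Let the second sample $(\bC',\pi')$ given $\bv$, then sample $M_3$ according to $b_{\bC'}$, and answer $M_3^{\pi'}$. With any remaining probability they answer arbitrarily. They win with probability at least the expected total weight of these terms. By Claim~\ref{clm:matrix}, that weight is at most $2^{-d}$.
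\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2c6u}]
Apply Lemma~\ref{lem:hyper} with $W=\Omega$ and $\delta=2^{-k}$, using Lemmas~\ref{lem:6comp} and~\ref{lem:6sound}. We have $\log N=O(r\log|\cC|+r^2)=O(k^2)$. Thus the reduction takes time $2^{O(\log^4n)}$, and $2\delta=2^{-\Omega(\sqrt{\log N})}$.
\end{proof}

\section{Hardness of coloring 4-colorable 4-uniform hypergraphs}\label{sec:4c4u}

We keep the notation of Section~\ref{sec:2c6u} and double the queries as in~\cite{GHHSV}. Let $\Omega=\cC^r\times\cQ\times\cQ$, with the uniform measure.

\medskip\noindent{\bf 4-Color 4-Uniform Test}
\begin{enumerate}
\item Choose $\bC,\bC',\eta_1,\eta_2,\eta_3$ as in Section~\ref{sec:2c6u}.
\item Choose independent uniform $p_1,\dots,p_4\in\cQ$, and query
\[(\bC,p_1,p_2),\quad(\bC,p_1+\eta_1,p_2+\eta_2),\quad(\bC',p_3,p_4),\quad(\bC',p_3+\eta_3,p_4).\]
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:4c4u}]
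For completeness, color $(\bC,p,p')$ by the pair of values of $p$ and $p'$. By the proof of Lemma~\ref{lem:6comp}, some $\eta_i$ evaluates to $1$. So the first two queries or the last two have different colors.

For soundness, let $A$ have density at least $2^{-k}$. Let $A_\bC$ be its indicator on the table of $\bC$, with mean $\delta_\bC$. The probability that all four queries lie in $A$ is~\eqref{eq:weights}, with
\[a_\bC(M_1,M_2)=\widehat A_\bC(M_1,M_2)^2,\qquad b_\bC(M_3)=\sum_{M_4}\widehat A_\bC(M_3,M_4)^2.\]
Here $a_\bC(0,0)\ge\delta_\bC^4$ and $b_\bC(0)\ge\delta_\bC^2$. By~\eqref{eq:jensen} and Claim~\ref{clm:weights}, the probability is positive. Lemma~\ref{lem:hyper} applies as before, again with $\log N=O(k^2)$.
\end{proof}

\section{Hardness of coloring 5-colorable 3-uniform hypergraphs}\label{sec:5c3u}

Assume $\epsilon<1$ and fix an integer $s>5/\epsilon$. Implicit constants may now depend on $s$. Put
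\[t=\lceil2c_0s\rceil,\qquad r=\lceil\log n\rceil^s,\qquad\tau=2^{-\lceil r^{1-2/s}\rceil},\qquad\delta=2^{-\lceil r^{1-3/s}\rceil}.\]
By Bertrand's postulate, there are $s$ distinct odd primes between $(1000r)^{1/s}$ and $2^{s+1}(1000r)^{1/s}$. Let $q$ be their product and $\ell$ the largest of them. Then $1000r\le q=O(r)$ and $\ell=O(r^{1/s})$. Take the system of Theorem~\ref{thm:small}. It has $\log|\cC|=O(r^{1/s}\log r)$.

\paragraph{Tables.} View $\Z_q^X$ as the group of linear forms in $X$. For a constraint $C$, let $H_C\cong\Z_q^w$ be the subgroup generated by its scope. Put $m=(w-1)s$. For each variable $x$ in the scope, fix a chain of subgroups
\[H_C=H_0\supset H_1\supset\dots\supset H_m=\Z_qx\]
in which every step has prime index. Each index divides $q$, so it is at most $\ell$. A \emph{link} is a triple $\kappa=(C,x,j)$ with $0\le j<m$. We write $H_\kappa=H_j$ and $H'_\kappa=H_{j+1}$, and call $\kappa$ a \emph{top link} if $j=0$.

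A tuple $\bk=(\kappa_1,\dots,\kappa_r)$ of links defines the \emph{table}
\[G_\bk=\Z_qx_0\times H_{\kappa_1}\times\dots\times H_{\kappa_r}.\]
All tables are subgroups of $\Z_qx_0\times(\Z_q^X)^r$, and $\Omega$ is their union in that group. Thus a point may belong to many tables. The measure $\mu$ chooses a uniform $\bk$ and then a uniform point of $G_\bk$. Every table contains the \emph{shift} $\xi=(x_0,0,\dots,0)$.

\paragraph{Noise.} Suppose $\kappa_i$ is a top link whose constraint is the form $b_ix_0+L_i$, with $L_i\in H_{\kappa_i}$. Let $\zeta_i\in G_\bk$ have $b_ix_0$ in position $0$, $L_i$ in position $i$, and zero elsewhere. The \emph{noise} of the table is
\[\eta=\sum_{i:\ \kappa_i\text{ is a top link}}\nu_i\zeta_i.\]
The coefficients $\nu_i$ are independent. Each is uniform in $\Z_q$ if the constraint is exact, and uniform in $\{0,1\}$ if it is small.

\medskip\noindent{\bf 5-Color 3-Uniform Test}
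\begin{enumerate}
\item Choose a uniform $\bk$, independent uniform $f,g\in G_\bk$, and independent noises $\eta_1,\eta_2,\eta_3$.
\item Query $f-g+\eta_1$, \ $f+g+\lfloor q/2\rfloor\xi+\eta_2$ \ and \ $f+\eta_3$.
\end{enumerate}

\begin{lemma}[Completeness]\label{lem:3comp}
If $\phi$ is satisfiable, the test always accepts some $5$-coloring.
\end{lemma}
\begin{proof}
Let $y$ be the assignment of Theorem~\ref{thm:small}. Define the \emph{phase} of $f=(f_0,\dots,f_r)$ by
\[\vartheta(f)=\frac1q\sum_{i=0}^rf_i(y)\in\R/\Z.\]
This is a homomorphism, defined independently of the table, and
\begin{equation}\label{eq:phase}
\vartheta(\xi)=1/q,\qquad\|\vartheta(\eta)\|\le r/q\le0.001\quad\text{for every outcome of the noise}.
\end{equation}
Divide $\R/\Z$ into five equal half-open arcs, and color each point by the arc containing its phase. The phases of the three queries satisfy
\[\|\vartheta_1+\vartheta_2-2\vartheta_3\|\ge\frac12-\frac1{2q}-0.004>\frac25.\]
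If they lay in one arc, the left side would be at most $\|\vartheta_1-\vartheta_3\|+\|\vartheta_2-\vartheta_3\|\le2/5$.
\end{proof}

\begin{lemma}[Soundness]\label{lem:3sound}
If $\phi$ is unsatisfiable, every $A\subseteq\Omega$ with $\mu(A)\ge\delta$ contains a query tuple.
\end{lemma}

Identify $A$ with its indicator, and let $A_\bk$ be its restriction to $G_\bk$. Define functions $G_\bk\to[0,1]$ by
\[\widetilde A_\bk(f)=\E_\eta A(f+\eta),\qquad\overline A_\bk(f)=\E_{j\in\Z_q}\widetilde A_\bk(f+j\xi).\]
Both have the same mean as $A_\bk$, and $\overline A_\bk$ is invariant under translation by $\xi$. The main step, proved below, says that in some dense table the two functions have nearly the same Fourier coefficients.

\begin{claim}\label{clm:shift}
If $\phi$ is unsatisfiable and $\mu(A)\ge\delta$, there is a $\bk$ such that $A_\bk$ has mean at least $\delta/2$ and every Fourier coefficient of $\widetilde A_\bk-\overline A_\bk$ has modulus at most $\tau$.
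\end{claim}

\begin{proof}[Proof of Lemma~\ref{lem:3sound}]
Condition on the table of Claim~\ref{clm:shift}, and drop the subscript. All three queries lie in $A$ with probability
\[\E_{f,g}\big[\widetilde A(f-g)\,\widetilde A(f+g+\lfloor q/2\rfloor\xi)\,\widetilde A(f)\big].\]
For any three functions on the table,
\[\E_{f,g}[F_1(f-g)F_2(f+g)F_3(f)]=\sum_\alpha\widehat F_1(\alpha)\widehat F_2(\alpha)\widehat F_3(-2\alpha).\]
Since $q$ is odd, $\alpha\mapsto-2\alpha$ is a bijection. If two of the functions are bounded by $1$, Cauchy--Schwarz and Parseval bound the sum by the largest Fourier coefficient of the remaining one. So we may replace each $\widetilde A$ by $\overline A$, at a total cost of $3\tau$, and then drop the shift.

The set $\{\overline A\ge\delta/4\}$ has density at least $\delta/4$. By Lemma~\ref{lem:ap}, the probability is at least
\[(\delta/4)^3(\delta/8)^{(c_2\log\ell)^s}-3\tau=2^{-O(r^{1-3/s}\log^sr)}-3\tau>0.\qedhere\]
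\end{proof}

To prove Claim~\ref{clm:shift}, we use a projection game $\cG(\alpha_0)$ for each nonzero $\alpha_0\in\Z_q$. The first prover receives a uniform link $\kappa$ and answers with a homomorphism $H_\kappa\to\Z_q$. The second receives a subgroup $J$, equal to $H_\kappa$ or $H'_\kappa$ with probability $1/2$ each, and answers with a homomorphism $J\to\Z_q$. The second prover sees $J$ only as a subset of $\Z_q^X$. The provers win if their answers agree on $J$ and, when $\kappa$ is a top link, the first answer together with $x_0=\alpha_0$ does not violate the constraint of $\kappa$.

\begin{claim}\label{clm:link}
If $\phi$ is unsatisfiable, $\cG(\alpha_0)$ has value at most $1-\gamma/(2wm)$.
\end{claim}
\begin{proof}
Fix deterministic strategies, and let $\beta_J$ be the second prover's answer to $J$. Define $y(x_0)=\alpha_0$, and $y(x)=\beta_{\Z_qx}(x)$ for each $x$ that occurs in a scope. Suppose the provers win all $2wm$ question pairs belonging to a constraint $C$. Along each chain of $C$, the answer $\beta_{H_j}$ equals the first prover's answer, so it restricts to $\beta_{H_{j+1}}$. Therefore $\beta_{H_C}(x)=y(x)$ throughout the scope. The condition on top links now shows that $y$ does not violate $C$. By Theorem~\ref{thm:small}, this fails for at least a $\gamma$ fraction of the constraints.
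\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:shift}]
The Fourier coefficient of $\widetilde A_\bk-\overline A_\bk$ at $\alpha$ is zero if $\alpha(\xi)=0$. Otherwise it is $\widehat A_\bk(\alpha)\E\chi_\alpha(\eta)$. Call $\bk$ \emph{bad} if some coefficient has modulus above $\tau$. At least a $\delta/2>\tau$ fraction of the tables have mean at least $\delta/2$. So it suffices to show that at most a $\tau$ fraction are bad.

Suppose not. Choose a witnessing $\alpha=\alpha^\bk$ for each bad $\bk$. There is then an $\alpha_0\ne0$ such that at least a $\tau/q$ fraction of all tuples are bad and have $\alpha(\xi)=\alpha_0$. Call these tuples \emph{selected}. For them,
\[|\widehat A_\bk(\alpha)|\ge\tau\qquad\text{and}\qquad|\E\chi_\alpha(\eta)|\ge\tau.\]
Let $\alpha_i$ be the restriction of $\alpha$ to the factor $H_{\kappa_i}$. For a top link, $\alpha(\zeta_i)$ is the value of its form under $(\alpha_0,\alpha_i)$. The expectation $\E\chi_\alpha(\eta)$ is a product over the top links. A violated exact constraint contributes a factor of $0$. By~\eqref{eq:cos}, a violated small constraint contributes a factor of modulus at most $e^{-2\gamma^2}$. Hence at most
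\[b=\lceil\ln(1/\tau)/(2\gamma^2)\rceil=O(r^{1-2/s})\]
of the answers $\alpha_i$ fail the condition on top links.

We next sample a uniform point of $G_\bk$ in a way that exposes copies of $\cG(\alpha_0)$. Write $\mathcal U_H$ for the uniform distribution on $H$. Since $[H_\kappa:H'_\kappa]\le\ell$, there is a probability distribution $\mathcal D_\kappa$ on $H_\kappa$ with
\begin{equation}\label{eq:mixture}
\mathcal U_{H_\kappa}=\frac1\ell\cdot\frac{\mathcal U_{H_\kappa}+\mathcal U_{H'_\kappa}}2+\Big(1-\frac1\ell\Big)\mathcal D_\kappa.
\end{equation}
Let $T\subseteq[r]$ contain each element with probability $1/\ell$, independently of one another and of $\bk$. Choose $f_0$ uniformly, and draw $f_i$ from $\mathcal D_{\kappa_i}$ for $i\notin T$. For $i\in T$, choose $J_i$ to be $H_{\kappa_i}$ or $H'_{\kappa_i}$ with equal probability, and draw $f_i$ uniformly from $J_i$. By~\eqref{eq:mixture}, given $\bk$, the point $f$ is uniform in $G_\bk$.

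The provers share $\omega=(T,f_0,(\kappa_i,f_i)_{i\notin T})$. Given $\omega$, the pairs $(\kappa_i,J_i)$ for $i\in T$ are independent question pairs of $\cG(\alpha_0)$. The first prover knows $\bk$, and answers $(\alpha_i)_{i\in T}$ if it is selected. The second knows the function
\[B:\ J=\prod_{i\in T}J_i\to\{0,1\},\qquad B\big((f_i)_{i\in T}\big)=A(f),\]
because $A$ is a single function on $\Omega$. It answers $\beta:J\to\Z_q$ with probability $|\widehat B(\beta)|^2$. In all remaining cases the answers are arbitrary.

Fix a selected $\bk$. Given $\omega$ and $J$, the expectation of $A(f)\overline{\chi_\alpha(f)}$ is $\widehat B(\alpha|_J)$ times a complex number of modulus one. Consequently,
\[\E_{\omega,J}\big[\,|\widehat B(\alpha|_J)|^2\ \big|\ \bk\big]\ge|\widehat A_\bk(\alpha)|^2\ge\tau^2.\]
So, with probability at least $\tau^3/q$ overall, $\bk$ is selected and $\beta=\alpha|_J$. The provers then lose at most $b$ copies. By Claim~\ref{clm:link} and Lemma~\ref{lem:rep}, however, that probability is at most
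\[(e^2r/b)^b\exp(-\Omega(r/\ell))=\exp\!\big(O(r^{1-2/s}\log r)-\Omega(r^{1-1/s})\big).\]
This is less than $\tau^3/q=\exp(-O(r^{1-2/s}))$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $(c,h)=(5,3)$]
The order of every table divides $q^{1+wr}$. Hence $\mu$ is the image of the uniform distribution on a set $W$ of size $(wm|\cC|)^rq^{1+wr}$, and the query tuples can be listed in time $|W|^{O(1)}$. Apply Lemma~\ref{lem:hyper}, with uniformity $3$ or any larger constant, using Lemmas~\ref{lem:3comp} and~\ref{lem:3sound}. We obtain
\[\log N=O(r^{1+1/s}\log r)\le r^{1+2/s},\]
so the reduction takes quasi-polynomial time. Since $s>5/\epsilon$, we have $(1+2/s)(1-\epsilon)<1-3/s$. Therefore $2\delta\le2^{-(\log N)^{1-\epsilon}}$.
\end{proof}

\section{Hardness of coloring with fewer promised colors}\label{sec:grid}

We keep the parameters, tables and noise of Section~\ref{sec:5c3u}. Let $(\sigma_{ij})$ be a fixed $m_1\times m_2$ matrix of rationals in $[0,1)$. The following test makes $h=m_1m_2$ queries.

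\medskip\noindent{\bf Grid Test}$(\sigma)$
\begin{enumerate}
\item Choose a uniform $\bk$, independent uniform points $f_1,\dots,f_{m_1},g_1,\dots,g_{m_2}\in G_\bk$, and independent noises $\eta_{ij}$.
\item Query $f_i+g_j+\lfloor q\sigma_{ij}\rfloor\xi+\eta_{ij}$ for all $i,j$.
\end{enumerate}

\begin{lemma}[Completeness]\label{lem:gcomp}
For each $(c,h)\in\{(4,6),(3,8),(2,60)\}$, there is a matrix $\sigma$ with $h$ entries such that, if $\phi$ is satisfiable, the test always accepts some $c$-coloring.
\end{lemma}
\begin{proof}
Color by phase, using $c$ equal half-open arcs. By~\eqref{eq:phase}, the phase of query $(i,j)$ is within $0.002$ of the \emph{ideal phase} $\vartheta(f_i)+\vartheta(g_j)+\sigma_{ij}$.

For $c=4$ take $m_2=3$, and for $c=3$ take $m_2=4$. In both cases use the columns $(0,j/m_2)$ for $0\le j<m_2$. In some column, the two ideal phases are at distance at least $\frac12-\frac1{2m_2}$. This exceeds $1/c+0.004$, so the two queries have different colors.

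For $c=2$, use the twenty columns $(0,j/5,j'/4)$ with $0\le j<5$ and $0\le j'<4$. In some column, measured from the first ideal phase, the second lies in $[0.27,0.47]$ and the third lies in $[0.51,0.76]$. The three gaps between these points are all at most $0.49$. So every closed arc of length $0.49$ contains one of them. Each of the two half-circles contains such an arc at distance $0.005$ from its endpoints. Hence both colors occur among the three queries.
\end{proof}

\begin{lemma}[Soundness]\label{lem:gsound}
If $\phi$ is unsatisfiable, every $A\subseteq\Omega$ with $\mu(A)\ge\delta$ contains a query tuple.
\end{lemma}
\begin{proof}
Condition on the table of Claim~\ref{clm:shift}. All the queries lie in $A$ with probability
\[\E\prod_{i,j}\widetilde A(f_i+g_j+\lfloor q\sigma_{ij}\rfloor\xi).\]
Replace the factors by $\overline A$ one at a time. When replacing factor $(i,j)$, fix all the variables other than $f_i$ and $g_j$. The other factors multiply to $F(f_i)F'(g_j)$, where $F,F'$ take values in $[0,1]$. With $D=\widetilde A-\overline A$, we have for every $z$ in the table
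\[\big|\E_{f,g}[F(f)F'(g)D(f+g+z)]\big|\le\sum_\alpha|\widehat D(\alpha)|\,|\widehat F(-\alpha)|\,|\widehat{F'}(-\alpha)|\le\tau.\]
After all the replacements, the shifts can be dropped. Two applications of Jensen's inequality give
\[\E\prod_{i,j}\overline A(f_i+g_j)=\E_{f_1,\dots,f_{m_1}}\Big[\Big(\E_g\prod_i\overline A(f_i+g)\Big)^{m_2}\Big]\ge\big(\E\overline A\big)^{m_1m_2}.\]
So the probability is at least $(\delta/2)^h-h\tau>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} in the remaining cases]
Apply Lemma~\ref{lem:hyper}, using Lemmas~\ref{lem:gcomp} and~\ref{lem:gsound}. The set $W$ and the parameter $\delta$ are those of Section~\ref{sec:5c3u}, so the same bounds on the running time and on $2\delta$ hold.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:mult}}\label{app:mult}

A nonzero homomorphism is nonzero on at least half of its domain. Applying this to one argument at a time proves the first item.

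For the second item, we use the linearity test~\cite{BLR93,BCLR08}: a map between finite abelian groups that fails additivity with probability $\beta<1/6$ is $2\beta$-close to a homomorphism. For every $\beta$, the distance is therefore at most $6\beta$. This is the case $t=1$.

We proceed by induction on $t$, for all target groups at once. For each fixing of the last $t-1$ arguments, replace $F$ by a nearest homomorphism in the first argument. The resulting map $F_1$ is $6\beta$-close to $F$. It fails additivity in each other argument with probability at most $\beta+3\cdot6\beta=19\beta$.

View $F_1$ as a map $G^{t-1}\to\mathrm{Hom}(G,\Gamma)$. A nonzero discrepancy in $\mathrm{Hom}(G,\Gamma)$ is detected by at least half of the points of $G$. So this map fails additivity in each argument with probability at most $38\beta$. By induction, it is $38\cdot50^{t-1}\beta$-close to a multi-additive map. Viewing both as maps $G^t\to\Gamma$ does not increase their distance. Finally, $6+38\cdot50^{t-1}\le50^t$.\qed

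\section{Proof of Lemma~\ref{lem:ap}}\label{app:ap}

Write $\Lambda(B)$ for the probability in the lemma. We may assume $\beta>0$.

First let $G$ be a vector space over $\F_p$, where $p\le\ell$ is an odd prime. Here we use the standard averaging argument of Varnavides; sharper bounds are in~\cite{FL17}. Ellenberg and Gijswijt~\cite{EG17} proved that a subset of $\F_p^m$ with no nonconstant three-term progression has size at most three times the number of vectors in $\{0,\dots,p-1\}^m$ whose sum is at most $(p-1)m/3$. By Hoeffding's inequality, such a subset has density at most $3e^{-m/18}$. This is less than $\beta/2$ for $m=\lceil18\ln(7/\beta)\rceil$.

Choose a uniform affine map $\F_p^m\to G$. The preimage of $B$ has expected density $\beta$. So, with probability at least $\beta/2$, it has density at least $\beta/2$ and contains a nonconstant progression. There are at most $p^{2m}$ nonconstant progressions, and each is mapped to a uniform progression of $G$. Hence
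\[\Lambda(B)\ge(\beta/2)\,p^{-2m}\ge(\beta/2)^{E}\]
for some $E=O(\log\ell)$ with $E\ge1$, independent of $\beta$ and $p$.

For general $s$, we show by induction that $\Lambda(B)\ge(\beta/2)^{E_s}$, where $E_1=E$ and $E_s=(E_{s-1}+1)E\le(2E)^s$. Write $G=G_1\times G_2$, where $G_2$ is the component for one prime and $G_1$ is the product of the other $s-1$ components. Let $B_x\subseteq G_2$ and $B^y\subseteq G_1$ denote the fibers of $B$. For a uniform progression $(x_1,x_2,x_3)$ in $G_1$, let $\beta'$ be the density of $B_{x_1}\cap B_{x_2}\cap B_{x_3}$. By induction and convexity,
\[\E\beta'=\E_y\Lambda(B^y)\ge(\beta/2)^{E_{s-1}}.\]
The single-prime case and convexity now give
\[\Lambda(B)\ge\E\Lambda(B_{x_1}\cap B_{x_2}\cap B_{x_3})\ge\E\big[(\beta'/2)^E\big]\ge\big(\tfrac12(\beta/2)^{E_{s-1}}\big)^E\ge(\beta/2)^{E_s}.\]
This completes the proof.\qed

\end{document}
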